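# Finite-time blow-up for the Serre–Green–Naghdi equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that solutions of the Serre–Green–Naghdi equations with strictly positive initial depth can run dry, and blow up, in finite time. Over every smooth periodic bottom that is not flat, this happens for $C^\infty$ data. The proof starts from a self-similar solution of the hydrostatic limit and uses a scaling invariance to control the linearization about it. Over a flat bottom we prove blow-up at lower regularity, in $H^\mu\times H^{\mu+1}$ for some $\mu>1/2$.

## 1. Introduction

Dispersion is added to the shallow water equations in order to replace shocks by smooth waves. For weakly nonlinear models this can succeed for all time: the classical Boussinesq system, for instance, has global smooth solutions [3, 16]. The standard fully nonlinear model is the Serre–Green–Naghdi system (SGN) [8, 13, 17]:
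$$
\begin{gathered}
h_t+(hu)_x=0,\qquad h\dot u+P_x=-b'h\left(g+\ddot b+\tfrac12\ddot h\right),\\
P=h^2\left(\tfrac12(g+\ddot b)+\tfrac13\ddot h\right).
\end{gathered}\tag{1}
$$
Here $h$ is the depth, $u$ is the mean velocity, $y=b(x)$ is the bottom, $g>0$ is gravity, and a dot denotes $\partial_t+u\partial_x$. We take all functions to be $L$-periodic in $x$.

The dispersive terms in (1) carry powers of $h$, so they degenerate where the depth vanishes. Accordingly, the local existence theory assumes $\inf h>0$. See Li [14] for a flat bottom, and Alvarez-Samaniego & Lannes [1] and Israwi [12] for an uneven one. Inci [11] used Lagrangian coordinates to reach $H^\mu\times H^{\mu+1}$, $\mu>1/2$, in the flat case. The conserved energy gives no lower bound on $h$. This leaves a basic question: *can a solution of (1) with positive initial depth break down in finite time?*

To our knowledge, no such solution was known for any bottom. The closest result is due to Bae & Granero-Belinchón [4], following Camassa et al. [5]. It gives breakdown when the surface touches the bottom already at the initial time. Guelmame [9] proved blow-up for modified systems, such as SGN with surface tension. For the Euler equations, splash singularities [6] and collapsing cavities [15] are known, and the depth cannot vanish while the solution stays sufficiently regular [7].

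We show that the answer is yes. Whenever $b$ is not constant, there are $C^\infty$ data for which the depth reaches zero while $u_x$ and $h_{xx}$ blow up (Theorem 1). When $b$ is constant, the depth can reach zero from data which lie in $H^\mu\times H^{\mu+1}$, for some $\mu>1/2$, and are smooth except at one point (Theorem 9).

Our starting point is the idea of Ambrose, Simpson, Wright & Yang [2]. They proved ill-posedness of $u_t=2uu_{xxx}$ by placing a self-similar solution where the dispersion degenerates and then exploiting an additional scaling invariance. In (1) the effective gravity is $g+b''u^2$, which is negative for a fast current over a concave part of the bottom. There the hydrostatic limit of (1) has self-similar solutions that run dry. Their additional scaling invariance produces a *positive* solution of the linearized equation. We turn this into a barrier for the full system, which satisfies a maximum principle in suitable variables.

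**Remark 1.** The pressure $P$ is negative near the singularity of Theorem 1. This is allowed by the Cauchy theory of (1), but it means that the theorem should not be read as a statement about the Euler equations. In Theorem 9 the pressure is positive. We do not decide whether $C^\infty$ data can blow up over a flat bottom.

In Section 2 we deduce Theorem 1 from the existence of an asymptotically self-similar solution, which we construct in Section 3. Section 4 treats the flat bottom.

## 2. Self-similar solutions imply blow-up for (1)

Let $M=\int_0^Lh\,dx$ and label the particles by mass, $m\in\mathbb T=\mathbf R/M\mathbf Z$. Their positions satisfy $x(t,m+M)=x(t,m)+L$. Put
$$
\tau=x_m=1/h,\quad u=x_t,\quad v=u_m,\quad a=u_t,\quad Q=-P,
$$
and let $s=b'(x)$ and $\Gamma=g+b''(x)u^2$. Then (1) reads
$$
Q=-h^2\left(\tfrac12(\Gamma+sa)+\tfrac13h_{tt}\right),\qquad Q_m=a+s\left(\Gamma+sa+\tfrac12h_{tt}\right).\tag{2}
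$$
Eliminating $h_{tt}$ gives the equivalent system
$$
\tau_t=v,\qquad v_t=F,\qquad Q_m=E,\qquad a_m=F,\tag{3}
$$
where
$$
F=\frac{2v^2}{\tau}+3Q\tau^4+\tfrac32(\Gamma+sa)\tau^2,\qquad
E=a+s\left(\tfrac14(\Gamma+sa)-\tfrac32Q\tau^2\right).
$$

Given $(x,u)$, the last two equations in (3) form a linear periodic ODE for $(Q,a)$. It is uniquely solvable, since solutions of the homogeneous system satisfy
$$(Qa)_m=(1+s^2/4)a^2+3\tau^4Q^2.$$
Thus (1) is an ODE $x_{tt}=\mathcal A(x,x_t)$ on the set $\{\inf x_m>0\}$. The map $\mathcal A$ is smooth in each of the spaces $C^j$ ($j\ge1$), $W^{1,\infty}$ and $W^{2,p}$. In particular, solutions exist locally and are unique in these spaces.

It is convenient to place the singularity at $t=0$ and work with $t>0$. For $\delta\ge0$ set
$$\alpha=2+2\delta,\qquad \nu=4+3\delta.$$
We take $|m|\le M/2$, and write $f\asymp f'$ when $f/f'$ lies between positive constants.

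**Proposition 1.** *Let $b$ be smooth, periodic and nonconstant, and let $M>0$. For every sufficiently small $\delta>0$, there are $t_0>0$ and a smooth solution of (3) on $(0,t_0]\times\mathbb T$ such that:*

1. *$h\asymp(t+|m|^{1/\nu})^\alpha$;*
2. *$u$ is bounded;*
3. *$|h_t|\le Ch/t$, and $h_t(t,0)\asymp h(t,0)/t$.*

Section 3 contains the proof. The main result follows quickly.

**Theorem 1.** *Let $b$ be smooth, periodic and nonconstant, and let $M>0$. For every sufficiently small $\delta>0$, there are $T>0$ and a $C^\infty$ periodic solution of (1) on $[0,T)$ with $h>0$ and mass $M$, for which $h$ and $u$ stay bounded and, as $t\to T$,*
$$
\min_xh\asymp(T-t)^{2+2\delta},\qquad \|u_x\|_\infty\asymp\frac1{T-t},\qquad \|h_{xx}\|_\infty\ge\frac c{(T-t)^2}.
$$

*Proof.* Take the solution from Proposition 1. Then $\min h\asymp t^\alpha$. Since $u_x=-h_t/h$ in the Lagrangian variables, $\|u_x\|_\infty\asymp1/t$.

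The minimum of $h$ is attained at a label with $|m|\le Ct^\nu$. For a large fixed $K$ and small $t$, the depth at $m=Kt^\nu$ exceeds the minimum by at least $t^\alpha$. These two particles are at distance $O(t^{\nu-\alpha})$. Taylor's formula therefore gives $\|h_{xx}\|_\infty\ge ct^{3\alpha-2\nu}=ct^{-2}$.

Finally, (1) is invariant under $(h,u)(t,x)\mapsto(h,-u)(t_0-t,x)$. Take $T=t_0$. ∎

## 3. Construction of the asymptotically self-similar solution

We first construct a self-similar solution of the hydrostatic limit and correct it to an approximate solution of (3). We then solve (3) exactly on $[t_1,t_0]$, with one boundary condition at each end of the time interval. The estimates are uniform in $t_1$, and we conclude by letting $t_1\to0$.

### 3.1. The profile

Setting $s=0$ and $\Gamma=-2$ in (2), and dropping $h_{tt}$, gives
$$
(1/h)_{tt}=(h^2)_{mm}.\tag{4}
$$
We call $f$ *homogeneous of degree $j$* if it is smooth on $\{t\ge0\}\setminus\{(0,0)\}$ and $f(\lambda t,\lambda^\nu m)=\lambda^jf(t,m)$.

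**Lemma 2.** *For $0\le\delta\le1$, equation (4) has a positive solution $h_0$ which is homogeneous of degree $\alpha$, satisfies $\partial_th_0>0$, and depends smoothly on $\delta$.*

*Proof.* We use the hodograph transformation, which is classical for this equation [18]. Let $n=1/(1+\delta)$ and solve
$$
(\cos^3\vartheta\;\Theta')'+n(n+3)\cos^3\vartheta\;\Theta=0,\qquad\Theta(0)=1,\quad\Theta'(0)=0.
$$
The solution is even. For $\vartheta>0$, as long as $\Theta>0$, the function $\cos^3\vartheta\,\Theta'$ is negative and decreasing. Since $\cos^{-3}\vartheta$ is not integrable at $\pi/2$, $\Theta$ has a first zero $\vartheta_*<\pi/2$. This zero is simple.

On the sector $(r,\zeta)=\varrho(\cos\vartheta,\sin\vartheta)$, $|\vartheta|\le\vartheta_*$, define
$$t=\varrho^n\Theta(\vartheta),\qquad h=r^2/8,\qquad\tau=1/h.$$
Then $t_{rr}+3t_r/r+t_{\zeta\zeta}=0$, which is the same as $t_{\tau\tau}+2h^3t_{\zeta\zeta}=0$. Hence there is a function $m$, odd in $\zeta$, with
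$$m_\zeta=t_\tau,\qquad m_\tau=-2h^3t_\zeta.$$
It has degree $n+3=n\nu$ in $\varrho$.

We have $t_r=\varrho^{n-1}(n\Theta\cos\vartheta-\Theta'\sin\vartheta)>0$. Therefore $t_\tau<0$, and the Jacobian of $(\tau,\zeta)\mapsto(t,m)$ is $J=t_\tau^2+2h^3t_\zeta^2>0$.

This map respects dilations and sends the two edges of the sector to the two halves of $\{t=0\}$. It thus induces a local diffeomorphism between the compact intervals of dilation orbits, taking ends to ends. Consequently it is a diffeomorphism onto the punctured half plane.

The inverse satisfies $\tau_t=\zeta_m=t_\tau/J<0$ and $\zeta_t=(h^2)_m$. This gives (4) and $h_t>0$. Every step depends smoothly on $\delta$. ∎

Put
$$\tau_0=1/h_0,\qquad R=h_0^{1/\alpha}\asymp t+|m|^{1/\nu},\qquad\varepsilon=R^\delta.$$
Acting on homogeneous functions, each of $h_0^{1/2}\partial_t$ and $h_0^2\partial_m$ gains a factor $\varepsilon$. The linearization of (4) in the variable $\tau$ is
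$$\mathcal M\sigma=\sigma_{tt}+(2h_0^3\sigma)_{mm}.$$

**Lemma 3.**

(a) *If $f$ is homogeneous of degree $j-2$, then $\mathcal M\sigma=f$ has a solution which is homogeneous of degree $j$.*

(b) *For small $\delta>0$ there is a homogeneous function $\sigma_*\asymp\varepsilon^3\tau_0$ with $\mathcal M\sigma_*=-d$, where $d=\delta\varepsilon^5\tau_0^2$.*

*Proof.* Write $\sigma=R^jS(\vartheta)$. The equation becomes a linear second order ODE on $[-\vartheta_*,\vartheta_*]$. Its leading coefficient does not vanish, because $\mathcal M$ is elliptic. Solving from $\vartheta=0$ proves (a).

Equation (4) has the additional scaling invariance $h\mapsto\lambda^{2/3}h(\lambda t,m)$. Hence
$$\left(t\partial_th_0+\tfrac23h_0\right)/h_0^2$$
lies in the kernel of $\mathcal M$. It has degree $-\alpha$, and it is strictly positive by Lemma 2. This is (b) for $\delta=0$. Keep its Cauchy data at $\vartheta=0$ and solve the ODE with $j=-\alpha+3\delta$ and $f=-d$. By continuous dependence, the solution is positive for small $\delta$. ∎

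From now on we fix such a $\delta\le1/6$. Then $R\le\varepsilon^6$ near the origin.

### 3.2. An approximate solution

In Sections 3.2 and 3.3, all $O(\cdot)$ estimates in powers of $\varepsilon$ may be differentiated. Each $\partial_t$ costs $R^{-1}$ and each $\partial_m$ costs $R^{-\nu}$.

For $|s_0|\le1$ let $\kappa=1+s_0^2$ and $\Gamma_0=-2\kappa^2$. Denote by $F_0,E_0$ the functions $F,E$ with $(s,\Gamma)$ frozen at $(s_0,\Gamma_0)$. The frozen form of (2) is
$$
Q=-h^2\left(\tfrac12(\Gamma_0+s_0a)+\tfrac13h_{tt}\right),\qquad\kappa a=Q_m-s_0\left(\Gamma_0+\tfrac12h_{tt}\right).\tag{5}
$$

Given $\tau=\tau_0(1+O(\varepsilon))$, start from $a=2s_0\kappa$ and apply these two formulas alternately. The $j$th round changes $a$ by $O(\varepsilon^j)$. Let $a[\tau]$ be the result of five rounds, and define $Q[\tau]$ from it by the first formula. Then
$$
\begin{gathered}
Q[\tau]=\kappa h^2(1+O(\varepsilon)),\qquad a[\tau]=2s_0\kappa+(h^2)_m+O(\varepsilon^2),\\
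\tau_{tt}=F_0,\qquad Q[\tau]_m=E_0+O(\varepsilon^6).
\end{gathered}\tag{6}
$$

**Lemma 4.** *There are $t_*>0$ and functions $\bar\tau>0$, $\bar Q$, $\bar a$, smooth on $([0,t_*]\times\mathbb T)\setminus\{(0,0)\}$, with $\int_{\mathbb T}\bar\tau\,dm=L$, such that near the origin*
$$
\bar\tau=\tau_0(1+O(\varepsilon)),\quad\bar Q=Q[\bar\tau],\quad\bar a=a[\bar\tau],\quad\bar a_m-\bar\tau_{tt}=O(\varepsilon^6\tau_0^2).
$$
*All bounds are uniform for $|s_0|\le1$.*

*Proof.* Near the origin take $\bar\tau=\tau_0+\tau_1+\tau_2+\tau_3$, with $\tau_j$ homogeneous of size $\varepsilon^j\tau_0$. The expression $a[\bar\tau]_m-\bar\tau_{tt}$ expands in homogeneous terms of size $\varepsilon^{j+2}\tau_0^2$, $j\ge0$.

The term with $j=0$ vanishes by (4). For $j=1,2,3$, the term is $-\mathcal M\tau_j$ plus an expression in $\tau_0,\dots,\tau_{j-1}$. We remove these terms in turn by Lemma 3(a), using zero Cauchy data.

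Each $\tau_j$ is locally integrable in $m$ at $t=0$. By construction, $\partial_t^2\tau_j$ is the $m$-derivative of a homogeneous function. Hence the integral of $\tau_j$ over a small fixed interval about $m=0$ is smooth in $t$ up to $t=0$. We may therefore extend $\bar\tau$ to a positive smooth function with integral $L$. The smooth extensions of $\bar Q$ and $\bar a$ are arbitrary. ∎

Write $\bar h=1/\bar\tau$ and $\bar v=\bar\tau_t$. For a small constant $\theta>0$ put
$$k=\theta\bar h^{1/2},\qquad l=\theta\bar h^2.$$
Then $k+|k_t|+|l_m|\le C\theta$, with $C$ independent of $s_0$. We choose the remaining parameters in the following order.

1. Fix $\theta$ so small that $k\le1/4$ and the terms marked $O(\theta)$ in the proof of Lemma 6 are at most $1/2$. Their constants depend only on Lemma 4 and on $\|b'\|_\infty$.
2. Choose a regular value $s_0$ of $b'$, inside its range, with $|s_0|\le\theta/2$. This is possible because $b'$ takes both signs. By periodicity there is $x_0$ with $b'(x_0)=s_0$ and $b''(x_0)<0$. Choose $U$ with $g+b''(x_0)U^2=\Gamma_0$.
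3. Take $m_0$ small, and then take $t_0$ small depending on $m_0$.

We write $o(1)$ for a quantity that can be made arbitrarily small by the last choice. Constants are independent of $m_0$ and $t_0$ unless indicated.

### 3.3. A barrier for the linearized system

We call $|m|\le m_0$ the *inner zone* and $|m|\ge m_0$ the *outer zone*. Let $\mathbf 1$ be the indicator of the inner zone. Set $\bar s=s_0$ there, and in the outer zone set
$$\bar s=b'\Big(x_0+\int_0^m\bar\tau(0,m')\,dm'\Big).$$

A vector $z=(\sigma,\xi,q,p)$ will represent the perturbation $(-\sigma,-\xi,q,p)$ of $(\tau,v,Q,a)$. Define
$$
\begin{aligned}
F'z&=3\bar\tau^4q+\tfrac32\bar s\bar\tau^2p-\mathbf 1\,(A\sigma+B\xi),\\
E'z&=(1+\bar s^2/4)p-\tfrac32\bar s\bar\tau^2q+\mathbf 1\,3s_0\bar Q\bar\tau\sigma.
\end{aligned}
$$
Here $A$ and $B$ are evaluated on the approximate solution:
$$
A=\partial_\tau F_0=6\kappa\bar\tau(1+O(\varepsilon)),\qquad B=\partial_vF_0=O(\varepsilon\bar\tau^{1/2}).\tag{7}
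$$
Our linear operator is
$$
\mathcal L_1z=\sigma_t-\xi,\quad\mathcal L_2z=\xi_t+\mathbf 1F'z,\quad\mathcal L_3z=q_m-E'z,\quad\mathcal L_4z=p_m-F'z.
$$
In the inner zone it is the linearization of the frozen system. In the outer zone we have omitted couplings that are harmless for short times. Functions are understood to be continuous on each closed zone, with a possible jump between the zones.

**Lemma 5.** *There are $z_b=(\sigma_b,\xi_b,q_b,p_b)$, with $q_b,p_b$ continuous, and positive functions $D_1,D_2$ such that*
$$
\begin{gathered}
\sigma_b,q_b>0,\qquad k|\xi_b|\le\tfrac12\sigma_b,\qquad l|p_b|\le\tfrac12q_b,\\
\mathcal L_1z_b=0,\quad\mathcal L_2z_b=-D_1,\quad|\mathcal L_3z_b|\le\tfrac12lD_2,\quad\mathcal L_4z_b\le-D_2.
\end{gathered}\tag{8}
$$
*In the inner zone,*
$$\sigma_b\asymp\varepsilon^3\bar\tau,\qquad q_b\asymp\varepsilon^3\bar h^2,\qquad D_1\asymp D_2\asymp\varepsilon^5\bar\tau^2.$$
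*In the outer zone,*
$$\sigma_b\asymp t_0^{1/2},\qquad D_1=t_0^{-1/2},\qquad D_2=2\bar\tau^4q_b.$$
*Moreover $\bar\tau^2q_b\ge c\varepsilon^3$ for $m_0\le|m|\le2m_0$, and $\bar\tau^2q_b\ge c/m_0$ for $|m|\ge2m_0$.*

*Proof. Inner zone.* Let $(q',p')$ be the derivative of $(Q[\tau],a[\tau])$ at $\bar\tau$ in the direction $-\sigma_*$. Then
$$q'=2\kappa h_0^3\sigma_*+O(\varepsilon^4h_0^2),\qquad p'=(2h_0^3\sigma_*)_m+O(\varepsilon^5).$$
Differentiating (6), we find that $z'=(\sigma_*,\partial_t\sigma_*,q',p')$ satisfies $\mathcal L_1z'=\mathcal L_2z'=0$ and $\mathcal L_3z'=O(\varepsilon^6)$. By Lemma 3(b),
$$\mathcal L_4z'=p'_m+\partial_t^2\sigma_*=-d+O(\varepsilon^6\tau_0^2).$$

Now choose $z''=(0,0,q'',p'')$ with $F'z''=-d/2$ and $E'z''=0$. This algebraic system has determinant $3\kappa\bar\tau^4$, so $q''=O(\varepsilon^5h_0^2)$ and $p''=O(\varepsilon^5)$. The sum $z_b=z'+z''$ satisfies
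$$\mathcal L_2z_b=-d/2,\qquad\mathcal L_3z_b=O(\varepsilon^6),\qquad\mathcal L_4z_b=-d/2+O(\varepsilon^6\tau_0^2).$$
Thus (8) holds with $D_1=d/2$ and $D_2=d/4$. The inner formulas define $q_*=q'+q''$ and $p_*=p'+p''=O(\varepsilon^4)$ on a fixed neighborhood of the origin.

*Outer zone.* Take $\sigma_b=t_0^{1/2}-t^2/(2t_0^{1/2})$ and $\xi_b=\partial_t\sigma_b$. These have the required properties.

Regard the outer zone as the interval $[m_0,M-m_0]$ and put
$$\hat q(m)=\exp\Big(-\tfrac32\int_{M/2}^m(\bar s-s_0)\,\bar\tau(0,m')^2\,dm'\Big).$$
At $t=0$ and for small $|m|$, the integrand is $O(R^2/|m|)$. Hence $\hat q\asymp1$, uniformly in $m_0$. Let $\chi$ be a standard cutoff, equal to $1$ for $|m|\le m_0$ and to $0$ for $|m|\ge2m_0$. Define
$$q_b=q_*^{\chi}\,(\hat q/m_0)^{1-\chi},\qquad p_b=\chi p_*.$$
The lower bounds on $\bar\tau^2q_b$ follow.

For $m_0\le|m|\le2m_0$ we have $q_b\ge q_*$, $\bar s=s_0+o(1)$, and
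$$|\partial_m\log q_b|\le C|\log m_0|/m_0\le C\varepsilon|\log m_0|\,\bar\tau^2=o(\bar\tau^2).$$
There we also have $|p_b|+\bar h^2|\partial_mp_b|=o(\bar\tau^2q_b)$. Therefore
$$\mathcal L_3z_b=\left(\tfrac32s_0+o(1)\right)\bar\tau^2q_b,\qquad\mathcal L_4z_b=-(3+o(1))\bar\tau^4q_b.$$
For $|m|\ge2m_0$ these formulas hold without error at $t=0$. By continuity they hold as written for $t\le t_0$. Since $\frac32|s_0|<\theta$, we obtain (8). ∎

Fix $0<t_1<t_0$. On $[t_1,t_0]\times\mathbb T$ define
$$
\|z\|=\sup\frac{|\sigma|+\bar h^{1/2}|\xi|}{\sigma_b}+\sup\frac{|q|+\bar h^2|p|}{q_b},
\qquad
\|f\|_*=\sup\frac{|f_2|}{D_1}+\sup\frac{\bar\tau^2|f_3|+|f_4|}{D_2}.
$$
We require $q$ and $p$ to be continuous and periodic, and we impose
$$
\sigma-k\xi=0\ \text{ at }t=t_1,\qquad\sigma+k\xi=0\ \text{ at }t=t_0.\tag{9}
$$

**Lemma 6.** *The problem $\mathcal Lz=(0,f_2,f_3,f_4)$ with (9) has a solution which depends linearly on $f$ and satisfies $\|z\|\le C\|f\|_*$. The constant depends only on $\theta$.*

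*Proof.* Introduce $w_{1,2}=\sigma\pm k\xi$ and $w_{3,4}=q\pm lp$. Then
$$
\begin{aligned}
\mp\mathcal L_1z-k\mathcal L_2z&=\mp\partial_tw_{1,2}+(k_t\pm1)\xi-k\mathbf 1F'z,\\
\mp\mathcal L_3z-l\mathcal L_4z&=\mp\partial_mw_{3,4}+l_mp\pm E'z+lF'z.
\end{aligned}\tag{10}
$$
Express the undifferentiated terms through $w$ and use (7).

In the first two equations, the diagonal coefficient is $(1+O(\theta))/2k$, and the coefficient coupling $w_1$ with $w_2$ is $-(1+O(\theta))/2k$. The coefficients of $w_3$ and $w_4$ are
$$-\mathbf 1\,k\bar\tau^4\Big(\frac32\pm\frac{3s_0}{4\theta}\Big)\le0.$$

In the last two equations, the diagonal coefficient is $(1+\bar s^2/4+O(\theta))/2l$, and the coefficient coupling $w_3$ with $w_4$ is $-(1+\bar s^2/4+O(\theta))/2l$. The coefficients of $w_1$ and $w_2$ are
$$-\tfrac12\mathbf 1\,\kappa\bar h\,(6\theta\mp3s_0+o(1))\le0.$$

So the system is cooperative. It has the form
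$$\mathcal Dw=\mathcal Cw+\tilde f,$$
where $\mathcal C$ is a nonnegative matrix, and $\mathcal D$ is $\operatorname{diag}(-\partial_t,\partial_t,-\partial_m,\partial_m)$ plus a positive diagonal matrix. The boundary conditions are $w_1(t_0)=w_2(t_1)=0$ and periodicity of $w_3,w_4$. With these conditions, $\mathcal D$ has an inverse $\mathcal S$ that preserves nonnegativity.

Let $W$ be the vector $w$ associated with $z_b$, and let $\Psi=(kD_1,kD_1,\frac12lD_2,\frac12lD_2)$. By (8), $W>0$ and $\mathcal DW\ge\mathcal CW+\Psi$. Hence
$$W\ge\mathcal S(\mathcal CW+\Psi).$$
Iterating this inequality gives $\sum_{j\ge0}(\mathcal{SC})^j\mathcal S\Psi\le W$.

By compactness, $\Psi\ge\eta\,\mathcal CW$ for some $\eta>0$, so that $\mathcal{SC}W\le W/(1+\eta)$. Thus $w=\sum_{j\ge0}(\mathcal{SC})^j\mathcal S\tilde f$ converges uniformly and solves the problem. Since $|\tilde f|\le C\|f\|_*\Psi$, we have $|w|\le C\|f\|_*W$ componentwise. ∎

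### 3.4. The nonlinear problem

Fix a smooth function $\varphi$ of integral one, supported near $M/2$, and put $\Pi f=f-\varphi\int_{\mathbb T}f\,dm$. Given $z$, set
$$
\tau=\bar\tau-\Pi\sigma,\quad v=\bar v-\Pi\xi,\quad Q=\bar Q+q,\quad a=\bar a+p,
$$
$$
u=U+\int_{t_1}^ta(t',0)\,dt'+\int_0^mv\,dm',
$$
$$
x=x_0+Ut+\int_{t_1}^t(t-t')a(t',0)\,dt'+\int_0^m\tau\,dm'.
$$
The projection ensures that $u$ is periodic and that $x(t,m+M)=x(t,m)+L$.

**Lemma 7.** *One can fix $m_0$ and $t_0$ so that, for every $t_1\in(0,t_0)$, some $z$ with $\|z\|\le1$ satisfies (9) and yields a solution of (3) on $[t_1,t_0]$.*

*Proof.* We solve
$$\sigma_t=\xi,\qquad\xi_t=\bar v_t-F,\qquad Q_m=E,\qquad a_m=F.\tag{11}$$
This suffices. Indeed $\int F\,dm=\int\bar v\,dm=0$, so $\Pi\xi_t=\xi_t$ and $v_t=F$. It follows that $x_t=u$ and $u_t=a$.

System (11) is $\mathcal Lz=(0,N_2,N_3,N_4)$, with
$$
N_2=\bar v_t-F+\mathbf 1F'z,\qquad N_3=E-\bar Q_m-E'z,\qquad N_4=F-\bar a_m-F'z.
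$$
We claim that on the ball $\|z\|\le1$, uniformly in $t_1$, both $\|N\|_*$ and the Lipschitz constant of $N$ are $o(1)$. Lemma 6 and the contraction principle then finish the proof. Each bound below on a term depending on $z$ also holds for its derivative in a direction of unit norm.

In the inner zone, $\tau+|v|\le CR^{-\alpha-1}$ and $|a|\le C$. Since $\nu-\alpha-1>1$, integration gives
$$
|s-s_0|+|\Gamma-\Gamma_0|\le C\left(|x-x_0|+|u-U|\right)\le CR\le C\varepsilon^6.\tag{12}
$$
For small $t_0$ this extends to $|m|\le2m_0$. We also have $\int_{\mathbb T}(|\sigma|+|\xi|)\,dm=o(1)$.

Observe that $\bar h^2F$ and $E$ are fixed smooth functions of $(s,\Gamma)$ and of the normalized variables
$$(\bar h\tau,\ \bar h^{3/2}v,\ \bar\tau^2Q,\ a).$$
In the inner zone these variables are perturbed by $O(\varepsilon^3)$, and $N$ has had the linear terms subtracted. Taylor's formula, (6), Lemma 4 and (12) give
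$$|N_2|+\bar\tau^2|N_3|+|N_4|\le C\varepsilon^6\bar\tau^2.$$
This is $o(1)$ relative to $D_1\asymp D_2\asymp\varepsilon^5\bar\tau^2$.

In the outer zone, $|N_2|\le C(m_0)=o(D_1)$. The functions $F$ and $E$ are affine in $(q,p)$. Since $\tau/\bar\tau-1$ and $s-\bar s$ are $o(1)$, the terms of $\bar\tau^2N_3$ and $N_4$ that are linear in $(q,p)$ are $o(\bar\tau^4q_b)$.

The remaining terms are $O(\varepsilon^6\bar\tau^2)$ for $m_0\le|m|\le2m_0$, by (6), Lemma 4, (12) and the smallness of $t_0$. They are $O(\bar\tau^2)$ for $|m|\ge2m_0$. In both cases they are $o(D_2)$, by the last assertion of Lemma 5. This proves the claim. ∎

### 3.5. Smoothness

**Lemma 8.** *If $m_0$ and $t_0$ are small enough, the solutions in Lemma 7 are smooth in $m$. For each $j$ there are $C_j$ and $n_j$, independent of $t_1$, such that*
$$|\partial_m^j(\tau,v,Q,a)|\le C_j\bar\tau^{n_j}.$$

*Proof.* Regard $Q,a,x,u$ and the integrals in $\Pi$ as known. For each $m$, the function $\sigma$ then solves the scalar equation $\sigma_{tt}=\bar v_t-F$ with the Robin conditions (9). Its linearization is
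$$
-y_{tt}+F_vy_t+F_\tau y=f,\qquad(y-ky_t)(t_1)=c_1,\quad(y+ky_t)(t_0)=c_0.\tag{13}
$$
We claim that (13) is uniquely solvable. We also claim that if its data are bounded by a power of $\bar\tau$, then so are $y$ and $y_t$, uniformly in $m$ and $t_1$.

In the outer zone the coefficients are bounded by $C(m_0)$. Integrating $(y\mp ky_t)_t$ from the two ends gives
$$\|y\|_{C^1}\le C(m_0)\left(t_0\|y\|_{C^1}+\|f\|_\infty+|c_0|+|c_1|\right).$$
This proves the claim there for small $t_0$.

In the inner zone, $F_\tau\ge5\bar\tau$ and $|F_v|\le\bar\tau^{1/2}$. Given $n$, let $\varpi=\bar\tau^n+K_n$. For $K_n$ large,
$$\bar h^{1/2}|\varpi_t|+\bar h|\varpi_{tt}|\le C_n\varepsilon\bar\tau^n\le\varpi/2,$$
because $\bar\tau$ is bounded wherever $C_n\varepsilon>1/2$. Hence the operator in (13) maps $\varpi$ to at least $4\bar\tau\varpi$, and $\varpi\pm k\varpi_t\ge\varpi/2$. The maximum principle gives unique solvability and the bound on $y$.

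Since $F_v=4\tau_t/\tau$, we also have $(\tau^{-4}y_t)_t=\tau^{-4}(F_\tau y-f)$. Integrating backward from $t_0$ bounds $y_t$, because $\bar\tau(t',m)\le C\bar\tau(t,m)$ for $t'\ge t$. The claim follows. Note that $m_0$ and $t_0$ do not depend on $n$.

The two one-sided values of $\sigma$ at $|m|=m_0$ solve the same scalar problem. The outer estimate, applied to their difference, shows that they agree. Thus $(\sigma,\xi)$ is continuous.

Suppose now that $(\sigma,\xi)$ is $C^{j-1}$ in $m$, with derivatives bounded by powers of $\bar\tau$. The equations $(x,u,Q,a)_m=(\tau,v,E,F)$ give the same conclusion for $(x,u,Q,a)$ up to order $j$. By the implicit function theorem, $(\sigma,\xi)$ is $C^j$. Finally, $\partial_m^j\sigma$ solves (13) with data bounded by a power of $\bar\tau$. The claim completes the induction. ∎

### 3.6. Final steps

*Proof of Proposition 1.* By Lemma 8, the functions $x,x_t,x_{tt}$ are bounded in every $C^j$ on compact subintervals of $(0,t_0]$, uniformly as $t_1\to0$. A subsequence converges to a solution of $x_{tt}=\mathcal A(x,x_t)$. This solution is smooth in both variables, because $\mathcal A$ is smooth.

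The bound $\|z\|\le1$ passes to the limit. Since $|\partial_t\tau_0|\asymp\varepsilon\tau_0^{3/2}$, in the inner zone we obtain
$$h=h_0(1+O(\varepsilon)),\qquad h_t=\partial_th_0\,(1+O(\varepsilon)).$$
In the outer zone, $h$, $1/h$ and $h_t$ are bounded. This proves properties 1 and 3. Property 2 follows from (12) and $u_m=v$. ∎

## 4. The flat bottom

When $b=0$, system (3) becomes
$$
h_{tt}=\frac{3P}{h^2}-\frac{3g}2,\qquad-P_{mm}+\frac{3P}{h^4}=\frac{2h_t^2}{h^3}+\frac{3g}{2h^2}.\tag{14}
$$
The maximum principle gives $P>0$, so the mechanism of Section 3 is not available. A different self-similar scaling still leads to blow-up.

**Theorem 9.** *Let $b=0$. For every $\beta>1$ sufficiently close to $1$, there are $T>0$, $p\in(1,2)$ and a periodic solution of (1) with $h>0$ and*
$$(h,u)\in C([0,T);W^{1,p}\times W^{2,p}),$$
*which is smooth except at one point in each period and satisfies*
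$$\min_xh\asymp(T-t)^\beta,\qquad\int_0^T\|u_x\|_\infty\,dt=\infty.$$

By Sobolev embedding, this solution belongs to $H^\mu\times H^{\mu+1}$ with $\mu=\frac32-\frac1p>\frac12$.

### 4.1. Regularization and scaling

We reset the notation. Let
$$1<\beta\le\tfrac32,\qquad\nu=\beta+2,\qquad\gamma=\beta/\nu\in\left(\tfrac13,\tfrac37\right],\qquad R=t+|m|^{1/\nu}.$$
Fix an even function $\omega$ on $\mathbb T$ which is smooth and positive away from $0$ and equals $|m|$ near $0$. Put $f=\omega^\gamma$.

We again reverse time, and release the fluid from rest with the cusped depth $f$. We will show that the cusp fills in at the self-similar rate $h\asymp R^\beta$.

To regularize, we take the data $h=e:=f+\eta$ and $h_t=0$, where $0<\eta\le1$. The solution is even. Define
$$\Phi=\int_0^t(t-t')P\,dt',\qquad\Phi_0=\Phi(t,0),\qquad H=h+\tfrac34gt^2.$$
Both $\Phi$ and $H$ are increasing and convex in $t$, and
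$$H_{tt}=3\Phi_{tt}/h^2,\qquad\Phi_{mm}=1/e-1/h.\tag{15}$$
Below, $c$, $C$ and $t_0$ are independent of both $\beta$ and $\eta$, while $C_\beta$ may depend on $\beta$.

### 4.2. Bounds at the self-similar rate

**Lemma 10.** *Let $\varrho=R+\eta^{1/\beta}$. The regularized solution exists on an interval $[0,t_0]$, on which*
$$
\begin{gathered}
\Phi_0\ge ct^{3\beta},\qquad|\Phi-\Phi_0|\le CtR^{3\beta},\qquad\Phi+\varrho\Phi_t\le C\varrho^{3\beta},\\
h\ge c\varrho^\beta,\qquad h+\varrho|h_t|\le C_\beta\varrho^\beta.
\end{gathered}
$$

*Proof.* We make the bootstrap assumption $h\ge e/2$. By (15), $(H^3)_{tt}\ge9P$. Hence
$$
H^3\ge e^3+9\Phi,\qquad e\le H\le e+12\Phi/e^2.\tag{16}
$$
Substituting in the second equation of (15) gives
$$
-\tfrac32gt^2e^{-2}\le\Phi_{mm}\le\min\left(e^{-1},\ 12e^{-4}\Phi-\tfrac34gt^2e^{-2}\right).\tag{17}
$$
Now $\Phi_{mm}$ has mean zero and $\int f^{-2}dm\le C$. Therefore
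$$
\int|\Phi_{mm}|\,dm\le Ct^2,\qquad|\Phi-\Phi_0|\le Ct^2|m|\le CtR^{3\beta}.\tag{18}
$$

*Lower bound.* Splitting the integral at $m=\Phi_0^{1/(3\gamma)}$ shows that
$$I:=\int_0^{M/2}\min(f^{-1},12f^{-4}\Phi_0)\,dm\le C\Phi_0^{2/(3\beta)}.$$
Let $J(m)=\max_{[0,m]}\Phi_m$. Since $\Phi_m(t,0)=0$ and $\Phi\le\Phi_0+mJ$, (17) implies
$$J(m)\le I+12\int_0^mm'f^{-4}J\,dm'.$$
As $\int|m|f^{-4}dm\le C$, Gronwall's inequality gives $J\le CI$.

Next integrate (17) over $[0,M/2]$, retaining the term $-\frac34gt^2e^{-2}$ on $[M/4,M/2]$. This yields
$$0=\Phi_m(t,M/2)\le C(I+\Phi_0)-ct^2.$$
Hence $\Phi_0\ge ct^{3\beta}$.

By (16) and (18), $H\ge cR^\beta$ for small $t$. Since $\beta\le3/2$, it follows that $h\ge\frac34H\ge\frac34e$. This closes the bootstrap and proves $h\ge c\varrho^\beta$.

*Continuation.* Integrating the second equation of (14) gives
$$
\|P\|_\infty+\|P_m\|_\infty\le C\int\left(h_t^2h^{-3}+h^{-2}\right)dm.\tag{19}
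$$
Here we used $P>0$ and $\int h^{-4}dm\ge c$. The latter follows from Jensen's inequality and the conservation of $\int h^{-1}dm$. The energy $\int(\frac12u^2+\frac16h_t^2+\frac g2h)\,dm$ is also conserved. Thus $P$ is bounded for fixed $\eta$, and the solution continues to a uniform time $t_0$.

*Upper bound.* On the set $S=\{e^3\le\Phi_0\}$ we have $R^{3\beta}\le C\Phi_0$. For small $t$, (16) and (18) then give $H\ge2e$ on $S$. Thus $h\ge\frac32e$ and $\Phi_{mm}\ge1/(3e)$ there, so that
$$\int_Se^{-1}dm\le Ct^2.$$
In particular $S\ne\mathbb T$. If $\Phi_0\ge8\eta^3$, then $|S|\ge c\Phi_0^{1/(3\gamma)}$, and the last inequality gives $\Phi_0^{2/(3\beta)}\le Ct^2$. In all cases, $\Phi\le C\varrho^{3\beta}$.

After halving $t_0$, convexity gives $\Phi_t\le C\varrho^{3\beta-1}$. Finally, an integration by parts shows that
$$0\le H_t\le C\int_0^t\Phi_{tt}\,\varrho^{-2\beta}dt'\le C_\beta\varrho^{\beta-1}.$$
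The remaining estimates follow. ∎

We can now remove the regularization. Lemma 10 and (19) give
$$
\|P\|_\infty+\|P_m\|_\infty\le C_\beta\int R^{-\nu}dm\le C_\beta\log(2/t).\tag{20}
$$
For $m\ne0$, the derivative $y=h_m$ solves
$$
y_{tt}+Vy=3P_m/h^2,\qquad V=6P/h^3,\qquad y(0)=f',\quad y_t(0)=0.\tag{21}
$$
Hence $(h,h_t)$ is equicontinuous away from $m=0$.

Along a sequence $\eta\to0$, it converges boundedly, and locally uniformly for $m\neq0$. By the elliptic equation in (14), $P$ then converges for every $t>0$. The limit solves (14) in $L^\infty$ for $t>0$. It satisfies (20), (21), and Lemma 10 with $\varrho=R$. Repeated differentiation of (14) shows that it is smooth for $t>0$, $m\ne0$.

### 4.3. Regularity at the cusp

**Lemma 11.** *If $\beta$ is sufficiently close to $1$, then $|h_m|+|h_{tm}|\le C_\beta|m|^{-3/\nu}$ on $[0,t_0]$.*

*Proof.* Fix $m\ne0$ and put $r=|m|^{1/\nu}$. For $t\ge r$, Lemma 10 gives $\Phi\asymp t^{3\beta}$ and $\Phi_t\le Ct^{3\beta-1}$, uniformly in $\beta$.

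Let $N>2$ and $t\ge Nr$, and write $H(t)=Kt^\beta$. Then $K\ge c$. By convexity, $h(t')\le CKt^{\beta-1}t'$ for $r\le t'\le t$. Thus (15) gives
$$Kt^\beta\ge cK^{-2}t^{3-2\beta}\int_{t/N}^{t/2}\Phi_{tt}\,\frac{dt'}{t'^2}.$$
Integrating by parts twice, we obtain
$$K^3\ge c\int_{1/N}^{1/2}\lambda^{3\beta-4}\,d\lambda-C.$$
The right side exceeds any prescribed $K_0^3$ if we first take $N$ large and then take $\beta$ close to $1$. For a suitable $K_0$, another integration by parts gives
$$
\int_t^{t_0}V\,dt'\le CK_0^{-3}\int_t^{t_0}\Phi_{tt}\,t'^{-3\beta}dt'\le\frac1{4t},\qquad t\ge Nr.\tag{22}
$$

This is Hille's nonoscillation condition [10], and we recall its consequence. By (22), monotone iteration produces a solution $0\le w\le1/(2t)$ of $w=\int_t^{t_0}(V+w^2)\,dt'$. Then $y_0=\exp\int_{Nr}^tw\,dt'$ is a positive, increasing, concave solution of $y_{tt}+Vy=0$. In particular $0\le y_0'\le1/(2Nr)$.

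The solution with data $(0,1)$ at time $t'\ge Nr$ is $y_0(t)y_0(t')\int_{t'}^ty_0^{-2}$. For $t\ge t'$ it is also increasing and concave, so its derivative lies in $[0,1]$. Duhamel's formula for (21) now gives, for $t\ge Nr$,
$$|y_t(t)|\le C\Big(\frac{|y(Nr)|}r+|y_t(Nr)|+\int_0^{t_0}\frac{|P_m|}{h^2}\,dt'\Big).$$

On the earlier interval $[0,\min(Nr,t_0)]$, Lemma 10 gives $\int V\,dt\le C(N)/r$. Gronwall's inequality therefore bounds $|y|/r+|y_t|$ there by a constant times $|f'|/r+\int|P_m|h^{-2}dt$. Combining the two intervals and using (20), we find
$$|y_t|\le C_\beta\left(|f'|/r+r^{1-2\beta}(1+|\log r|)\right)\le C_\beta r^{-3}.$$
Integration in time gives the bound on $y$. ∎

*Proof of Theorem 9.* Choose $1<p<\nu/3$. By Lemma 11 and evenness, $h$ and $h_t$ belong to $W^{1,p}(\mathbb T)$. For $t>0$ the depth is bounded below, so $(x,u)\in W^{2,p}\times W^{2,p}$.

Local existence in this space, together with uniqueness in $W^{1,\infty}$, shows that the solution is continuous in time with values in it. Returning to the variable $x$ gives the stated regularity.

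By Lemma 10, $h\asymp R^\beta$. Thus $\min h\asymp t^\beta$, and $\dot h/h=-u_x$ forces $\int_0^{t_0}\|u_x\|_\infty\,dt=\infty$. We reverse time, and adjust the period by the scaling $(t,x,h,u)\mapsto(\lambda t,\lambda^2x,\lambda^2h,\lambda u)$. ∎

## References

1. B. Alvarez-Samaniego and D. Lannes. A Nash–Moser theorem for singular evolution equations. Application to the Serre and Green–Naghdi equations. *Indiana Univ. Math. J.* 57, 2008.
2. D. M. Ambrose, G. Simpson, J. D. Wright and D. G. Yang. Ill-posedness of degenerate dispersive equations. *Nonlinearity* 25, 2012.
3. C. J. Amick. Regularity and uniqueness of solutions to the Boussinesq system of equations. *J. Differential Equations* 54, 1984.
4. H. Bae and R. Granero-Belinchón. Singularity formation for the Serre–Green–Naghdi equations and applications to abcd-Boussinesq systems. *Monatsh. Math.* 198, 2022.
5. R. Camassa, G. Falqui, G. Ortenzi, M. Pedroni and C. Thomson. Hydrodynamic models and confinement effects by horizontal boundaries. *J. Nonlinear Sci.* 29, 2019.
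6. A. Castro, D. Córdoba, C. Fefferman, F. Gancedo and J. Gómez-Serrano. Finite time singularities for the free boundary incompressible Euler equations. *Ann. of Math.* 178, 2013.
7. Z. Geng and R. Granero-Belinchón. A unified approach towards the impossibility of finite time vanishing depth for incompressible free boundary flows. arXiv:2202.11943.
8. A. E. Green and P. M. Naghdi. A derivation of equations for wave propagation in water of variable depth. *J. Fluid Mech.* 78, 1976.
9. B. Guelmame. On the blow-up scenario for some modified Serre–Green–Naghdi equations. *Nonlinear Anal.* 224, 2022.
10. E. Hille. Non-oscillation theorems. *Trans. Amer. Math. Soc.* 64, 1948.
11. H. Inci. On a Lagrangian formulation of the 1D Green–Naghdi system. Preprint, 2021.
12. S. Israwi. Large time existence for 1D Green–Naghdi equations. *Nonlinear Anal.* 74, 2011.
13. D. Lannes. Modeling shallow water waves. *Nonlinearity* 33, 2020.
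14. Y. A. Li. A shallow-water approximation to the full water wave problem. *Comm. Pure Appl. Math.* 59, 2006.
15. T. Luo and S. Yang. Cavity collapse and kinetic energy concentration in three-dimensional free-boundary Euler flow. arXiv:2610.23605.
16. M. E. Schonbek. Existence of solutions for the Boussinesq system of equations. *J. Differential Equations* 42, 1981.
17. F. Serre. Contribution à l'étude des écoulements permanents et variables dans les canaux. *La Houille Blanche*, 1953.
18. B. A. Trubnikov and S. K. Zhdanov. Unstable quasi-gaseous media. *Phys. Rep.* 155, 1987.
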